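\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Non-local equations on arbitrary measures]{H\"older continuity and heat kernel bounds\\ for non-local equations on arbitrary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study non-local diffusion on a metric space with a measure $\mu$, for symmetric measurable kernels comparable to $d(x,y)^{-s}$. When $s<3$, we show that the De Giorgi--Nash--Moser theory needs no assumption on $\mu$ except that long jumps have finite rate. We prove two-sided heat kernel bounds, persistence of H\"older continuity, and the elliptic Harnack inequality, with constants independent of the space and of the measure. The exponent $3$ is sharp. For larger $s$, the same results hold under a one-sided condition on $\mu$ which does not imply doubling. The proof follows test functions backward in time, and controls their spreading by an entropy of order less than one.
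\end{abstract}
\maketitle

\section{Introduction and the main result}

Let $(X,d)$ be a complete separable metric space and let $s>0$. Let $\mu\ne0$ be a Borel measure on $X$ such that
\begin{equation}\label{gamma}
\gamma(x,r):=\int_X\max\{r,d(x,y)\}^{-s}\,d\mu(y)<\infty
\end{equation}
for one, and hence for every, pair $x\in X$, $r>0$. Our subject is the equation
\begin{equation}\label{eq}
\partial_tw(t,x)=\int_X[w(t,y)-w(t,x)]\,K(t,x,y)\,d\mu(y),
\end{equation}
where $K$ is symmetric, measurable and comparable to $d(x,y)^{-s}$.

For Lebesgue measure on $\R^N$ and $s=N+\alpha$ with $0<\alpha<2$, solutions are H\"older continuous; see Komatsu \cite{Kom}, Kassmann \cite{Kas}, and Caffarelli, Chan and Vasseur \cite{CCV}. Choi \cite{Choi} showed that a H\"older norm of the initial datum persists for all time, by adapting the duality method of Kiselev and Nazarov \cite{KN}. In applications, however, the measure is often very irregular. It may describe an image domain or a cloud of samples \cite{GO}, the density of a flock \cite{ST}, or the eigenvalues of a random matrix \cite{EY}. It is therefore natural to ask what the theory really requires of $\mu$.

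The general results known to us all assume that $\mu$ is doubling. Chen and Kumagai \cite{CK} proved two-sided heat kernel bounds for Ahlfors regular measures. Such bounds were characterized by Grigor'yan, Hu and Hu \cite{GHH}, by Chen, Kumagai and Wang \cite{CKW}, and most recently by Murugan \cite{Mur}. Muckenhoupt weights are treated in \cite{BDOR}, and reflection on Ahlfors regular domains in \cite{CC}. We show that \emph{for $s<3$ nothing is required beyond \eqref{gamma}}, and that this is false for every $s\ge3$.

\begin{defn}\label{def_K}
Let $\Lambda\ge1$. A Borel function $K$ satisfies the \emph{kernel condition} if, for all $t\ge0$ and $x\ne y$,
\begin{equation}\label{K}
K(t,x,y)=K(t,y,x),\qquad \Lambda^{-1}d(x,y)^{-s}\le K(t,x,y)\le\Lambda\, d(x,y)^{-s}.
\end{equation}
It is \emph{$\nu$-regular}, where $0<\nu\le1$, if in addition
\begin{equation}\label{Kreg}
|K(t,x,y)-K(t,x',y)|\le\Lambda\, d(x,x')^\nu d(x,y)^{-s-\nu}\quad\text{when }d(x,x')\le\tfrac12d(x,y).
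\end{equation}
\end{defn}

The kernel $d(x,y)^{-s}$ itself is $1$-regular, with $\Lambda=\Lambda(s)$. We write $B(x,r)$ for the open ball and put $V(x,r):=r^s\gamma(x,r)$. The next definition is needed only when $s\ge3$.

\begin{defn}\label{def_mu}
Let $D,A>0$. The measure $\mu$ satisfies the \emph{$(D,A)$-condition} if, for every ball $B(x_0,r)$, there is a Borel set $G\subset[r,2r]$ of length $|G|\ge r/2$ such that
\[
\mu(B(x,h))\le A\,(h/r)^D\,V(x_0,r)\quad\text{whenever }0<h\le r\text{ and }\operatorname{dist}(d(x_0,x),G)<h.
\]
We call $(s,\mu)$ \emph{admissible} if either $s<3$, or $\mu$ satisfies the $(D,A)$-condition for some $D>s-2$. By \emph{the parameters} we mean $s,\Lambda$ in the first case, and $s,\Lambda,D,A$ in the second.
\end{defn}

\begin{rem}\label{examples}
The following pairs are admissible.

(I) Any measure on $\R$ with $s=1+\alpha$, $\alpha<2$, and any measure on $\R^2$ with $s=2+\alpha$, $\alpha<1$, subject only to \eqref{gamma}. This includes all finite point clouds, and Lebesgue measure restricted to an arbitrary Borel set.

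(II) Any Ahlfors regular measure of dimension $D$, with $s=D+\alpha$ and $0<\alpha<2$. Here $G=[r,2r]$.

(III) A measure $\varrho\,dx$ on $\R^N$ with $s=N+\alpha$, $0<\alpha<2$, such that
\[
\Big(r^{-N}\int_{B(x,4r)}\varrho^p\Big)^{1/p}\le A'\,r^{-N}V(x,r)\quad\text{for all }x,r,
\]
for some $p\ge1$ with $p>(N-1)/(2-\alpha)$; see Lemma \ref{lem_every}. No condition is placed on $1/\varrho$.
\end{rem}

We abbreviate $u_{xy}:=u(x)-u(y)$ and set
\[
\E_t(u,v):=\frac12\iint_{x\ne y}u_{xy}v_{xy}K(t,x,y)\,d\mu\,d\mu,\qquad \F:=\{u\in L^2(\mu):\E_0(u,u)<\infty\}.
\]
The Hilbert space $\F$ is dense in $L^2(\mu)$ by Lemma \ref{lem_cut}. Hence Lions' theorem \cite{LM} gives, for each $w_0\in L^2$, a unique \emph{weak solution} $w(t)=P_tw_0$. This means that $w\in C([0,\infty);L^2)\cap L^2_{loc}([0,\infty);\F)$, $w(0)=w_0$, and $\frac{d}{dt}\int w\varphi\,d\mu=-\E_t(w,\varphi)$ for all $\varphi\in\F$.

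For $x\ne y$ and $b>0$ define
\[
H_b(t,x,y):=\sup_{R\ge d(x,y)}\frac{t}{R^s}\,e^{-bt\gamma(x,R)},\qquad \tau(x,y):=\frac1{\gamma(x,d(x,y))}.
\]
The quantity $\tau(x,y)$ is the natural time scale for the distance from $x$ to $y$. We write $[w]_{d,\beta}$ and $[w]_{\tau,\beta}$ for the essential suprema over $x\ne y$ of $|w_{xy}|/d(x,y)^\beta$ and $|w_{xy}|/\tau(x,y)^\beta$.

\begin{thm}\label{main}
Let $(s,\mu)$ be admissible and let $K$ satisfy the kernel condition. There are $\beta>0$ and $C\ge1$, depending only on the parameters, such that the following hold for every $t>0$.

$(I)$. There are functions $a_t\ge0$ and $p_t\ge0$ with
\[
P_tf(x)=a_t(x)f(x)+\int_{y\ne x}p_t(x,y)f(y)\,d\mu(y),
\]
and, for almost every pair $x\ne y$,
\begin{equation}\label{HK}
C^{-1}H_C(t,x,y)\le p_t(x,y)\le C\,H_{1/C}(t,x,y).
\end{equation}
Moreover $a_t(x)=0$ for almost every $x$ with $\mu(\{x\})=0$ and $\gamma(x,0+)=\infty$.

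$(II)$. For $w_0\in L^2\cap L^\infty$,
\begin{equation}\label{intrinsic}
[P_tw_0]_{\tau,\beta}\le C\,t^{-\beta}\|w_0\|_{L^\infty}\qquad\text{and}\qquad[P_tw_0]_{\tau,\beta}\le C\,[w_0]_{\tau,\beta}.
\end{equation}

$(III)$. If $K$ is $\nu$-regular, then for $w_0\in L^2\cap L^\infty$,
\begin{equation}\label{metric}
[P_tw_0]_{d,\beta}\le C\,[w_0]_{d,\beta}.
\end{equation}
In this part $\beta$ and $C$ also depend on $\nu$.
\end{thm}

\begin{rem}
In case (II) of Remark \ref{examples}, for an unbounded space, we have $\gamma(x,r)\asymp r^{-\alpha}$. Then $\tau\asymp d^\alpha$ and $H_b\asymp t\,(d+t^{1/\alpha})^{-D-\alpha}$, so we recover the bounds of \cite{CK} and the persistence estimate of \cite{Choi} for kernels obeying \eqref{K}. (Choi allows more general behavior at long range, which we do not treat.) For general $\mu$ the exponential in $H_b$ is essential: it describes how a light cluster loses its heat to distant mass.

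Some regularity of $K$ is needed in $(III)$. Two very light points can be arbitrarily close, and measurable coefficients can couple them to the rest of the space at different rates.
\end{rem}

For the stationary equation, let $K$ be independent of $t$ and let $B=B(x_0,r)$. We call $u$ \emph{harmonic in $3B$} if the following three conditions hold: $u\in L^2(4B)$ has finite energy on $4B\times4B$; $\int|u|(1+d(x_0,\cdot))^{-s}d\mu<\infty$; and $\E(u,\varphi)=0$ for all $\varphi\in\F$ vanishing outside $3B$.

\begin{thm}\label{harnack}
Let $(s,\mu)$ be admissible and let $K$ satisfy the kernel condition. If $u\ge0$ on $X$ is harmonic in $3B$, then
\[
C^{-1}\bar u\le u\le C\,\bar u\quad\text{a.e. in }B,\qquad \bar u:=\frac1{\gamma(x_0,r)}\int_X\frac{u(y)\,d\mu(y)}{\max\{r,d(x_0,y)\}^s},
\]
where $C$ depends only on the parameters.
\end{thm}

\begin{thm}\label{sharp}
Let $s\ge3$ and $K=|x-y|^{-s}$, and consider finite subsets of $\R^2$ with uniform measures. Then the upper bound in \eqref{HK}, the estimate \eqref{metric} for any $\beta\in(0,1]$, and Theorem \ref{harnack} all fail to hold with constants independent of the set.
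\end{thm}

Thus $3$ is the exact threshold for a theory valid for all measures. For $s\ge3$ we do not claim that the $(D,A)$-condition is necessary.

\begin{rem}[The non-linear problem]
The equation that motivates \cite{CCV} and \cite{Choi} becomes, on a general measure,
\[
\partial_t\theta(t,x)=\int_X\phi'(\theta(t,y)-\theta(t,x))\,d(x,y)^{-s}\,d\mu(y),
\]
where $\phi\in C^2$ is even and $\Lambda^{-1}\le\phi''\le\Lambda$. A weak solution solves \eqref{eq} with the kernel $d^{-s}\int_0^1\phi''(\sigma\theta_{xy})\,d\sigma$, which satisfies \eqref{K}. So $\theta$ obeys \eqref{intrinsic}. For $s<3$, the constants are the same on every domain and every point cloud.
\end{rem}

\begin{rem}[Schr\"odinger equations]
Let $N+\alpha<3$. Let $\varrho_1,\varrho_2\in C^2(\R^N)$ be positive and integrable against $(1+|x|)^{-N-\alpha}$. Suppose both solve $(-\Delta)^{\alpha/2}\varrho=q\varrho$ in $B(0,4)$, for an arbitrary potential $q$ of either sign. Then $u=\varrho_2/\varrho_1$ is harmonic in $B(0,3)$ for $\mu=\varrho_1dx$ and $K=|x-y|^{-N-\alpha}$. Hence $\sup_{B(0,1)}u\le C(\alpha)\inf_{B(0,1)}u$, uniformly in $q$. This may be compared with the uniform boundary Harnack principle of \cite{BKK}.
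\end{rem}

We now describe the proof. An arbitrary measure need not satisfy any Sobolev, Nash or Faber--Krahn inequality, so the usual iterations are not available. We use three ingredients instead.

The first is a cutoff function that varies only across spheres near which $\mu$ is no more concentrated than length. Every measure has many such spheres, and this is why $3=1+2$ appears. Radial cutoffs adapted to the coefficients were used for local equations by Bella and Sch\"affner \cite{BS}.

The second is a version of Nash's moment bound \cite{Nash}. We replace his entropy by $\int p^{1-\kappa}d\mu$, which is bounded above and below for trivial reasons. Such powers are familiar from Moser iteration, for instance in \cite{FK}. The resulting estimate shows that a diffusion confined to a set of small measure moves slowly.

The third is that the set where a solution is large has small measure. Heat therefore leaves this set by long jumps before it can travel far inside it. This gives the pointwise bounds. H\"older continuity then follows as in \cite{KN,Choi}, from the competition between $L^1$ decay and spreading of test functions with mean zero.

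Two further works are related to ours. A Harnack inequality on $\R^N$ for kernels with unmatched upper and lower bounds appears in \cite{BBCK}. On ultrametric spaces, isotropic heat kernels can be computed explicitly for general measures \cite{BGPW}, and that formula suggests the shape of $H_b$.

Section 2 constructs the cutoffs and the approximate equations. Section 3 proves the main proposition, and Section 4 deduces Theorem \ref{main}. The Appendix contains the limit argument and the proofs of Theorems \ref{harnack} and \ref{sharp}.

\section{Preliminaries and lemmas}

From now on $(s,\mu)$ is admissible, and $c,C$ denote positive constants depending only on the parameters. Inequalities between functions hold almost everywhere, and suprema in space are essential suprema. On the diagonal we put $K=d^{-s}=\infty$, with $0\cdot\infty=0$. A \emph{density} is a bounded function $f\ge0$ with $\int f\,d\mu=1$.

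When a ball $B=B(x_0,r)$ is fixed, we write $\lambda B=B(x_0,\lambda r)$ and
\[
k(y):=\max\{r,d(x_0,y)\}^{-s},\qquad\gamma:=\gamma(x_0,r)=\int k\,d\mu,\qquad V:=r^s\gamma .
\]
As a function of $r$, $\gamma(x,r)$ is continuous, nonincreasing and tends to $0$, while $V(x,r)$ is nondecreasing. For $\lambda\ge1$ and $d(x,x')\le\lambda r$,
\begin{equation}\label{basic}
\mu(\lambda B)\le\lambda^sV,\qquad\gamma(x,r)\le\lambda^s\gamma(x,\lambda r),\qquad\gamma(x,r)\le(1+\lambda)^s\gamma(x',r).
\end{equation}
We use these facts without comment.

\begin{lem}\label{lem_every}
Every measure satisfies the $(1,24\cdot4^s)$-condition. A measure as in Remark \ref{examples} (III) satisfies the $(D,A)$-condition with $D=N-(N-1)/p$ and some $A=A(N,p,A')$.
\end{lem}
\begin{proof}
Let $m$ be a finite measure on $4B$, and let $\tilde m$ be its image under $d(x_0,\cdot)$. Let $G$ be the set of points of $[r,2r]$ where the Hardy--Littlewood maximal function of $\tilde m$ is at most $6m(4B)/r$. The weak type inequality gives $|G|\ge r/2$.

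Suppose $h\le r$ and $|d(x_0,x)-\rho|<h$ for some $\rho\in G$. Then $B(x,h)\subset\{|d(x_0,\cdot)-\rho|<2h\}\subset4B$, so
\[
m(B(x,h))\le24\,(h/r)\,m(4B).
\]
For the first claim take $m=\mu|_{4B}$. For the second take $m=\varrho^p\1_{4B}\,dx$ and apply H\"older's inequality on $B(x,h)$.
\end{proof}

So in all cases the $(D,A)$-condition holds with some $D>s-2$. Fix $q>1$ with $q(s-2)<D$, and define $\kappa\in(0,1/2)$ by $1/q+2\kappa=1$.

\begin{lem}\label{lem_cut}
For every ball $B=B(x_0,r)$ there is a $(2/r)$-Lipschitz function $\psi:X\to[0,1]$, equal to $0$ on $B$ and to $1$ outside $2B$, such that
\begin{equation}\label{cut}
\int_E\psi_{xy}^2\,d(x,y)^{-s}\,p(y)^\kappa\,d\mu(y)\le C\,\gamma\,V^{-2\kappa}\mu(E)^\kappa\,\|p\|_{L^1(3B)}^\kappa
\end{equation}
for all $x\in X$, all Borel sets $E\subset3B$ and all $p\ge0$. Moreover, $\F$ is dense in $L^2$.
\end{lem}
\begin{proof}
Let $\psi(x):=|G\cap[0,d(x_0,x)]|/|G|$. If $\psi_{xy}\ne0$ and $d(x,y)<h$, then $\operatorname{dist}(d(x_0,x),G)<h$. Therefore, for $j\ge0$, the set of $y$ with $\psi_{xy}\ne0$ and $d(x,y)<2^{-j}r$ has measure at most $A2^{-jD}V$. Summing over dyadic shells gives
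\[
\int_{3B}\big(\psi_{xy}^2d(x,y)^{-s}\big)^q\,d\mu(y)\le Cr^{-sq}V\Big(1+\sum_{j\ge0}2^{j(q(s-2)-D)}\Big)\le Cr^{-sq}V.
\]
H\"older's inequality with exponents $q,1/\kappa,1/\kappa$ now gives \eqref{cut}.

By \eqref{cut} with $p=1$ and by \eqref{gamma}, we have $1-\psi\in\F$. The space $\F$ is closed under taking maxima. The indicator of a bounded open set is an increasing limit of finite maxima of functions $1-\psi$, which proves density.
\end{proof}

We say that a symmetric Borel kernel $J(t,x,y)\ge0$ has \emph{bounded rate} if $\sup_{t,x}\int J(t,x,y)\,d\mu(y)<\infty$. In that case
\[
\LL^Ju(x):=\int[u(y)-u(x)]J(t,x,y)\,d\mu(y)
\]
is bounded on every $L^p$, and $\partial_tu=\LL^Ju$ is solved by Picard iteration. The solution operator $P^J_t$ preserves positivity, constants and integrals. Bounded solutions are Lipschitz in $t$, uniformly in $x$. By symmetry,
\begin{equation}\label{dual}
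\int(P^J_tf)\,g\,d\mu=\int f\,(P^{\check J}_tg)\,d\mu,\qquad\check J(t',x,y):=J(t-t',x,y).
\end{equation}

Fix $o\in X$, put $\langle x\rangle:=1+d(o,x)$, and for $0<\eps\le1$ let
\[
K_\eps(t,x,y):=\min\big\{K(t,x,y),\ \Lambda\big(\eps\max\{\langle x\rangle,\langle y\rangle\}\big)^{-s}\big\}.
\]
This kernel has bounded rate by \eqref{gamma}. We write $\LL^\eps$, $P^\eps_t$ and $\E^\eps$ for the corresponding objects. We have $K_\eps=K$ wherever $d(x,y)\ge\eps\max\{\langle x\rangle,\langle y\rangle\}$.

We call $B=B(x_0,r)$ \emph{visible} if $r\ge\eps\langle x_0\rangle$. In that case, for $x\in3B$ and $y\in X$, each of $d(x,y)$, $\eps\langle x\rangle$ and $\eps\langle y\rangle$ is at most $4\max\{r,d(x_0,y)\}$. Hence
\begin{equation}\label{low}
K_\eps(t,x,y)\ge c_0\,k(y)\quad\text{for }x\in3B,\ y\in X,\qquad c_0:=4^{-s}\Lambda^{-1}.
\end{equation}

We say that \emph{$\eps$ is small for $B$} if $\eps\le1/16$ and $\eps\langle x_0\rangle\le r/8$. Then $\eps$ is small for all larger concentric balls, and these balls are visible. The balls $B(z,d(x_0,z)/8)$ with $d(x_0,z)\ge2r$ are visible as well.

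Our hypotheses are unchanged by shifts and reversals of time. So every estimate below also holds from any initial time, and for the reversed kernel. The next lemma is proved in the Appendix.

\begin{lem}\label{lem_limit}
For $f\in L^2$ and $t>0$, we have $P^\eps_tf\rightharpoonup P_tf$ in $L^2$ as $\eps\to0$.
\end{lem}

\section{The main proposition and its proof}

The following proposition describes the evolution of a density which starts in a ball.

\begin{prop}\label{prop}
Let $\eps$ be small for $B=B(x_0,r)$. Let $f$ be a density vanishing outside $B$, and let $u(t)=P^\eps_tf$. There is a constant $C_0\ge2$ such that, for all $t>0$ and $R\ge2r$,
\begin{align}
&u(t)\le C_0\min\{tR^{-s},\,1/V(x_0,R)\}&&\text{outside }B(x_0,R),\label{P1}\\
&\int(u(t)-\lambda)_+\,d\mu\le e^{-c_0t\gamma(x_0,R)/2}&&\text{if }\lambda\ge C_0/V(x_0,R),\label{P2}\\
&u(t)\ge c\,t\,e^{-Ct\gamma}\,k&&\text{on }X.\label{P3}
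\end{align}
\end{prop}

The proof has five steps. In the first three, $B$ is an arbitrary ball with cutoff $\psi$.

\medskip
\noindent\textbf{STEP 1.} Concentration.

\begin{lem}\label{lem_conc}
Let $J$ be a symmetric kernel of bounded rate on $3B$ with
\begin{equation}\label{J}
0\le J(t,x,y)\le\Lambda\, d(x,y)^{-s}\,\1_{E_t}(x)\1_{E_t}(y),\qquad E_t\subset3B,\quad\mu(E_t)\le mV.
\end{equation}
If $F$ is $L$-Lipschitz, then
\[
\|P^J_t[F(\psi)]-F(\psi)\|_{L^\infty(3B)}\le CL\,(t\gamma m^\kappa)^{1/2}.
\]
\end{lem}
\begin{proof}
By \eqref{dual}, it suffices to bound $|\int F(\psi)(p(t)-p(0))\,d\mu|$. Here $p$ solves the equation on $3B$ for the reversed kernel, which we still call $J$, and $p(0)$ is a density with a positive lower bound. Then $p$ remains such a density.

Let $S(t):=\int_{3B}p^{1-\kappa}d\mu$. By H\"older's inequality, $0\le S\le CV^\kappa$. By symmetry,
\[
S'=\frac{1-\kappa}2\iint|p_{xy}|\,|(p^{-\kappa})_{xy}|\,J\,d\mu\,d\mu .
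\]
For $a\ge b>0$, concavity gives $1-(b/a)^\kappa\ge\kappa(1-b/a)$, which reads $a-b\le\kappa^{-1}ab^\kappa(b^{-\kappa}-a^{-\kappa})$. Consequently
\[
p_{xy}^2\le\kappa^{-1}\big(p(x)p(y)^\kappa+p(y)p(x)^\kappa\big)\,|p_{xy}|\,|(p^{-\kappa})_{xy}| .
\]
The Cauchy--Schwarz inequality and \eqref{cut} now give
\begin{align*}
\Big|\frac{d}{dt}\int F(\psi)\,p\,d\mu\Big|^2&=\frac14\Big|\iint F(\psi)_{xy}\,p_{xy}\,J\,d\mu\,d\mu\Big|^2\\
&\le CL^2S'\int p(x)\int_{E_t}\psi_{xy}^2\,d(x,y)^{-s}p(y)^\kappa\,d\mu(y)\,d\mu(x)\\
&\le CL^2S'\,\gamma\,V^{-\kappa}m^\kappa .
\end{align*}
Take square roots, integrate in time, and use $\int_0^t\sqrt{S'}\le(CtV^\kappa)^{1/2}$.
\end{proof}

\noindent\textbf{STEP 2.} A barrier.

\begin{lem}\label{lem_bar}
Let $0\le a<b\le1$ and $\Omega:=\{\psi<b\}\subset U\subset3B$. Let $J$ be as in Lemma \ref{lem_conc}, with $E_t\subset U$. Let $v$ be bounded on $[t_1,t_2]\times U$ and uniformly Lipschitz in time, with $v\le M$ for some $M\ge0$. Suppose that $v(t_1)\le0$ in $\Omega$, and that $\partial_tv\le\LL^Jv$ at those points of $(t_1,t_2)\times\Omega$ where $v>0$. Then
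\[
v\le\eta M\quad\text{on }[t_1,t_2]\times\{\psi\le a\},\qquad\eta:=\frac{C}{b-a}\big((t_2-t_1)\,\gamma\, m^\kappa\big)^{1/2}.
\]
\end{lem}
\begin{proof}
Let $F(\xi):=\min\{1,(\xi-a)_+/(b-a)\}$. Let $z$ solve $\partial_tz=\LL^Jz$ with $z(t_1)=F(\psi)+\eta/2$. By Lemma \ref{lem_conc}, $F(\psi)\le z\le F(\psi)+\eta$.

Thus $\zeta:=v-Mz$ is nonpositive at time $t_1$, and on $U\setminus\Omega$ at all times. Where $\zeta>0$ we have $v>0$, and so $\partial_t\zeta\le\LL^J\zeta\le C_J\sup_U\zeta_+(t)$, where $C_J$ bounds the rate of $J$. Gronwall's inequality gives $\zeta\le0$.
\end{proof}

\noindent\textbf{STEP 3.} A local $L^\infty$ estimate.

\begin{lem}\label{lem_sup}
Let $B$ be visible and let $f_0\ge0$ be a constant. Let $u\ge0$ on $[0,T]\times X$ be bounded and uniformly Lipschitz in time on $2B$. Suppose that $u(0)=0$ in $2B$, and that $\partial_tu\le\LL^\eps u+f_0$ in $(0,T)\times2B$. Then
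\[
u\le C\min\{T,1/\gamma\}\,I\quad\text{on }[0,T]\times B,\qquad I:=f_0+\sup_{t\le T}\int u(t)\,k\,d\mu .
\]
\end{lem}
\begin{proof}
We may assume $0<I<\infty$. Put $\vartheta:=\min\{T\gamma,1\}$ and $\Theta:=\vartheta I/\gamma$. For $j\ge0$ let $U_j:=\{\psi\le1-2^{-j}\}\subset2B$ and $M_j:=\sup_{[0,T]\times U_j}u$. We claim that, for every $\delta\in(0,1)$,
\begin{equation}\label{iter}
M_j\le\delta M_{j+2}+C_\delta\, Q^j\,\Theta,\qquad Q:=\max\{2^s,4^{1/\kappa}\}.
\end{equation}
The $M_j$ are bounded. So we can iterate \eqref{iter} with $\delta=Q^{-2}/2$ to get $M_0\le C\Theta$, which is the lemma.

Fix $j$, and put $a=1-2^{-j}$, $b=1-2^{-j-1}$, $\Omega=\{\psi<b\}$ and $U=U_{j+2}$. If $x\in\Omega$ and $y\notin U$, then $d(x,y)\ge2^{-j-3}r$. Since $x\in2B$, it follows that
\begin{equation}\label{far}
K_\eps(t,x,y)\le C2^{js}k(y).
\end{equation}
Let $\lambda:=L\Theta$, where $L\ge2$ will be chosen below, and let $E_t:=U\cap\{u(t)>\lambda\}$. By Chebyshev's inequality,
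\begin{equation}\label{cheb}
\int_{\{u(t)>\lambda\}}k\,d\mu\le\frac{\gamma}{L\vartheta}.
\end{equation}
Hence $J:=K_\eps\1_{E_t}(x)\1_{E_t}(y)$ satisfies \eqref{J} with $m=2^s/(L\vartheta)$.

Let $v_0:=(u-\lambda)_+$, and let $x\in\Omega$ be a point where $v_0>0$. Split the integral defining $\LL^\eps u(x)$ into the regions $E_t$, $\{u>\lambda\}\setminus U$ and $\{u\le\lambda\}$. Using \eqref{far} on the second region and \eqref{low} on the third, we obtain
\[
\partial_tv_0\le\LL^Jv_0+C_12^{js}I-c_0\,v_0\int_{\{u\le\lambda\}}k\,d\mu .
\]
If $\vartheta=1$, the last integral is at least $\gamma/2$ by \eqref{cheb}.

Choose $\ell=\ell(\delta)\ge1$ with $e^{-c_0\ell/2}\le\delta/2$. Given $t_2\le T$, let $t_1:=(t_2-\ell/\gamma)_+$. Then $t_2-t_1\le\ell\vartheta/\gamma$, and $t_1>0$ is possible only if $\vartheta=1$. The function
\[
v:=v_0-C_12^{js}I\,(t-t_1)-\1_{\{t_1>0\}}M_{j+2}\,e^{-c_0\gamma(t-t_1)/2}
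\]
therefore satisfies the hypotheses of Lemma \ref{lem_bar} with $M=M_{j+2}$. Here
\[
\eta\le C2^j\big(\ell\vartheta(L\vartheta)^{-\kappa}\big)^{1/2}\le C2^j(\ell L^{-\kappa})^{1/2}.
\]
We take $L=C_\delta4^{j/\kappa}$, so that $\eta\le\delta/2$. On $U_j$ we then have
\[
u(t_2)\le L\Theta+C_12^{js}\ell\,\Theta+\delta M_{j+2},
\]
which proves \eqref{iter}.
\end{proof}

\noindent\textbf{STEP 4.} Proof of \eqref{P1} and \eqref{P2}.

We return to the setting of Proposition \ref{prop}. Let $\rho:=d(x_0,z)\ge2r$. The ball $B'=B(z,\rho/8)$ is visible, and $f=0$ on $2B'$. Since $\int u\,d\mu=1$, Lemma \ref{lem_sup} gives
\[
u(t)\le C\min\{t,1/\gamma(z,\rho/8)\}\,\rho^{-s}\le C\min\{t\rho^{-s},1/V(x_0,\rho)\}\quad\text{on }B'.
\]
Countably many such balls, with $\rho\ge R$, cover the complement of $B(x_0,R)$. The right side is nonincreasing in $\rho$, so \eqref{P1} follows.

Now let $\lambda\ge C_0/V(x_0,R)$ and $E:=\{u(t)>\lambda\}$. By \eqref{P1}, $E\subset B(x_0,R)$. Also $\mu(E)\le1/\lambda\le V(x_0,R)/2$. So \eqref{low}, applied to the ball $B(x_0,R)$, gives
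\[
\int_{X\setminus E}K_\eps(t,x,y)\,d\mu(y)\ge\tfrac12c_0\gamma(x_0,R)\quad\text{for }x\in E.
\]
By symmetry of the kernel,
\[
\frac d{dt}\int(u-\lambda)_+\,d\mu=-\int_E\int_{X\setminus E}u_{xy}K_\eps\,d\mu(y)\,d\mu(x)\le-\frac{c_0}2\gamma(x_0,R)\int(u-\lambda)_+\,d\mu .
\]
This proves \eqref{P2}.

\medskip
\noindent\textbf{STEP 5.} Proof of \eqref{P3}.

It suffices to show that $u(t)\ge c\,t\,r^{-s}e^{-Ct\gamma}$ on $B$, because this can then be applied to each of the balls $2^jB$. The difficulty is that the mass may grow very quickly towards the edge of the ball. We first select a level set of $\psi$ adapted to this growth.

Let $U_j:=\{\psi\le2^{-j-1}\}$ for $j\ge0$, so that $B\subset U_j\subset2B$. Let $Q:=\max\{2^{s+1},8^{1/\kappa}\}$. Since $\mu(B)>0$, there is a smallest $n\ge2$ with $\mu(U_n)\ge Q^{-n}V$. Then $\mu(U_j)\le CQ^{-j}V$ for all $j<n$. Put $U:=U_{n-2}$ and $\Omega:=\{\psi<2^{-n}\}$.

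Let $x\in\Omega$. If $y\in U_j\setminus U_{j+1}$ with $j\le n-3$, then $d(x,y)\ge2^{-j-4}r$. If $y\notin U_0$, then $d(x,y)\ge r/8$. Therefore
\[
\int_{X\setminus U}K_\eps(t,x,y)\,d\mu(y)\le C\gamma\Big(1+\sum_{j\ge0}2^{js}Q^{-j}\Big)\le C\gamma .
\]
Put $c_1:=2^{-s}c_0$ and $J:=(K_\eps-c_1r^{-s})\1_{U\times U}$. By \eqref{low}, this kernel satisfies \eqref{J} with $m=CQ^{-n}$. Every bounded solution $z\ge0$ of $\partial_tz=\LL^\eps z$ satisfies
\begin{equation}\label{super}
\partial_tz\ge\LL^Jz-C_2\gamma z+c_1r^{-s}\int_Uz\,d\mu\quad\text{in }\Omega .
\end{equation}

We use Lemma \ref{lem_bar} on $[0,t]$, with $a=2^{-n-1}$ and $b=2^{-n}$. For a small constant $c_2$, we have
\[
\eta\le C(t\gamma2^{-n})^{1/2}\le\tfrac12\qquad\text{whenever }t\le t_*:=c_22^n/\gamma .
\]
First apply the lemma to $v(t')=1-e^{C_2\gamma t'}P^\eps_{t'}\1_U$, which is a subsolution by \eqref{super}. This gives $P^\eps_t\1_U\ge\frac12e^{-C_2\gamma t}$ on $U_n$. The same holds for the reversed kernel. So, by \eqref{dual}, every bounded integrable $g\ge0$ satisfies
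\[
\int_UP^\eps_tg\,d\mu\ge\tfrac12e^{-C_2\gamma t}\int_{U_n}g\,d\mu\qquad(t\le t_*).
\]
Together with \eqref{super}, this shows that
\[
v(t')=\tfrac12c_1r^{-s}t'\int_{U_n}g\,d\mu-e^{C_2\gamma t'}P^\eps_{t'}g
\]
is also a subsolution. A second application of the lemma gives
\begin{equation}\label{short}
P^\eps_tg\ge\tfrac14c_1\,t\,r^{-s}e^{-C_2\gamma t}\int_{U_n}g\,d\mu\quad\text{on }U_n,\qquad t\le t_*.
\end{equation}
With $g=f$, this is the desired bound for $t\le t_*$.

For $t>t_*$, divide $[0,t]$ into $l=\lceil t/t_*\rceil$ intervals of length $h\in[t_*/2,t_*]$. By \eqref{short}, each step multiplies the mass in $U_n$ by at least
\[
\tfrac14c_1\,h\gamma\,Q^{-n}e^{-C_2\gamma h}\ge e^{-C\gamma h}.
\]
The last inequality holds because $h\gamma\ge c_22^{n-1}$. We use this for the first $l-1$ steps, and \eqref{short} for the last one. The result is $u(t)\ge c\,h\,r^{-s}e^{-Ct\gamma}$ on $U_n$. Finally $h=t/l\ge te^{-l}$ and $l\le Ct\gamma$. This completes the proof of Proposition \ref{prop}.\qed

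\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of the part $(I)$]
Fix $x_0\ne y_0$ and put $d_0:=d(x_0,y_0)$. Let $f$ and $g$ be densities vanishing outside $B(y_0,d_0/10)$ and $B(x_0,d_0/10)$, respectively. We show that
\begin{equation}\label{pair}
c\,H_C(t,x_0,y_0)\le\int(P_tf)\,g\,d\mu\le C\,H_c(t,x_0,y_0).
\end{equation}
For the lower bound, apply \eqref{P3} to the ball $B(x_0,2R)$ for any $R\ge d_0$, and let $\eps\to0$.

For the upper bound, let $\eps$ be small for the two balls of radius $d_0/10$. By \eqref{dual},
\[
\int(P^\eps_tf)\,g\,d\mu=\int u\,\tilde u\,d\mu .
\]
Here $u$ is the evolution of $f$, and $\tilde u$ is the reversed evolution of $g$, each over time $t/2$. Every point is at distance at least $d_0/2$ from $x_0$ or from $y_0$. So \eqref{P1} gives $\min\{u,\tilde u\}\le\lambda_0:=C_3td_0^{-s}$, where $C_3:=2^sC_0$. Hence
\[
u\tilde u\le u\min\{u,\lambda_0\}+\tilde u\min\{\tilde u,\lambda_0\}.
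\]
The two terms are handled in the same way. With $m(\lambda):=\int(u-\lambda)_+\,d\mu\le1$, we have
\[
\int u\min\{u,\lambda_0\}\,d\mu\le2\int_0^{\lambda_0}m(\lambda)\,d\lambda .
\]
Write $\lambda=C_3tR^{-s}$ with $R\ge d_0$. If $t\gamma(y_0,R)\ge1$, then $\lambda\ge C_0/V(y_0,R)$ and \eqref{P2} applies. Otherwise we use $m\le1$. Since $\gamma(x_0,R)$ and $\gamma(y_0,R)$ are comparable, in both cases
\[
m(\lambda)\le Ce^{-2ct\gamma(x_0,R)}\le C\Big(\frac{H_c}{tR^{-s}}\Big)^2\le C\Big(\frac{H_c}{\lambda}\Big)^2,\qquad H_c=H_c(t,x_0,y_0).
\]
Thus $\int_0^{\lambda_0}m\,d\lambda\le\int_0^\infty\min\{1,CH_c^2\lambda^{-2}\}\,d\lambda\le CH_c$. Lemma \ref{lem_limit} now gives \eqref{pair}.

The operator $P_t$ is positive and contracts $L^\infty$, and $X$ is Polish. So there is a measure $\pi$ on $X\times X$ with $\int(P_tf)g\,d\mu=\int g(x)f(y)\,d\pi$. The restriction of $\pi$ to the diagonal has the form $a_t\mu$ with $0\le a_t\le1$.

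By \eqref{pair}, on $B(x_0,d_0/10)\times B(y_0,d_0/10)$ the measure $\pi$ has a density with respect to $\mu\otimes\mu$, lying between the two bounds there. By \eqref{basic}, replacing $(x_0,y_0)$ by another point of this product changes only the constants in these bounds. Countably many such products cover $\{x\ne y\}$, and \eqref{HK} follows.

It remains to treat $a_t$. Suppose that, for some $\delta>0$, the set
\[
Z:=\{x:\ a_t(x)>\delta,\ \mu(\{x\})=0,\ \gamma(x,0+)=\infty\}
\]
has positive measure. Choose $x_0\in Z$ such that $Z_r:=Z\cap B(x_0,r)$ has positive measure for every $r$. Apply \eqref{P2} to $f=\1_{Z_r}/\mu(Z_r)$ and let $\eps\to0$. We get
\[
\delta-C_0\,\mu(Z_r)/V(x_0,R)\le e^{-c_0t\gamma(x_0,R)/2}\qquad(R\ge2r).
\]
Letting $r\to0$ and then $R\to0$ gives a contradiction.
\end{proof}

We prove the parts $(II)$ and $(III)$ together. Fix $x_0$, and set
\[
\Phi(r):=1/\gamma(x_0,r)\ \text{ and }\ \nu:=\tfrac12\quad\text{in the part }(II),\qquad\Phi(r):=r\quad\text{in the part }(III).
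\]
In the part $(III)$, $\nu$ is the exponent in \eqref{Kreg}, and constants may depend on it. For $B=B(x_0,r)$ define the weight
\[
W(y):=\Phi(\max\{r,d(x_0,y)\})/\Phi(r)\ge1 .
\]

\begin{lem}\label{lem_test}
There are constants $\delta_0,c_3\in(0,1)$ and $C_4\ge1$ with the following property. Let $\eps$ be small for $B$, and let $h:=\delta_0/\gamma$. Let $\varphi(t)=P^\eps_t(f_1-f_2)$, where $f_1,f_2$ are densities vanishing outside $B$. Then, for $t\le h$,
\[
\int\varphi(t)\,d\mu=0,\qquad\int|\varphi(t)|\,W^\nu\,d\mu\le C_4,\qquad\int|\varphi(h)|\,d\mu\le2(1-c_3).
\]
\end{lem}
\begin{proof}
The first statement is conservation of the integral. For the third, \eqref{P3} shows that both $P^\eps_hf_1$ and $P^\eps_hf_2$ dominate $c\delta_0e^{-C\delta_0}k/\gamma$. We let $c_3$ be the integral of this function. It remains to prove the second statement and to choose $\delta_0$.

In the part $(II)$, \eqref{P1} gives $|\varphi(t)|\le Ch\,d(x_0,\cdot)^{-s}$ outside $2B$. Thus
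\[
\int_{X\setminus B(x_0,R)}|\varphi(t)|\,d\mu\le C\gamma(x_0,R)/\gamma\qquad(R\ge2r).
\]
It follows that $\int_{\{W\ge\lambda\}}|\varphi(t)|\,d\mu\le C/\lambda$ for $\lambda\ge2^s$, which bounds the moment of order $1/2$. Here any $\delta_0\in(0,1)$ will do.

In the part $(III)$ we use the mean zero property. For $L\ge1$ let
\[
\mathcal N:=\sup_{t\le h}\int|\varphi(t)|\min\{W,L\}^\nu\,d\mu<\infty .
\]
Take a point $z$ with $R:=d(x_0,z)\ge8r$. Put $B':=B(z,R/8)$, $B_0:=B(x_0,R/4)$ and $u:=|\varphi|\1_{X\setminus B_0}$. Then $u(0)=0$, and $K_\eps=K$ on $B_0\times2B'$. For $y\in2B'$ we have $\partial_tu\le\LL^\eps u+|F|$, where
\begin{align*}
F(t,y)&:=\int_{B_0}\varphi(x)K(t,x,y)\,d\mu(x)\\
&=\int_{B_0}\varphi(x)\big[K(t,x,y)-K(t,x_0,y)\big]d\mu(x)-K(t,x_0,y)\int_{X\setminus B_0}\varphi\,d\mu .
\end{align*}
By \eqref{K} and \eqref{Kreg}, both $|F|$ and $R^{-s}\int u\,d\mu$ are bounded by
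\[
CR^{-s}\int|\varphi(x)|\min\{1,d(x_0,x)/R\}^\nu\,d\mu(x)\le CR^{-s}\min\{R/r,L\}^{-\nu}\,\mathcal N .
\]
We apply Lemma \ref{lem_sup} in the visible ball $B'$, and cover $X\setminus8B$ by countably many such balls. This gives
\[
|\varphi(t,y)|\min\{W(y),L\}^\nu\le Ch\,d(x_0,y)^{-s}\,\mathcal N\qquad(y\notin8B,\ t\le h).
\]
Integrating, we find $\mathcal N\le16+C\delta_0\,\mathcal N$. We fix $\delta_0$ with $C\delta_0\le1/2$, and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of the parts $(II)$ and $(III)$]
Fix $r_0>0$, and let $\eps$ be small for $B(x_0,r_0)$. Let $w(t)=P^\eps_tw_0$, and let $\omega(t,r)$ be the essential oscillation of $w(t)$ on $B(x_0,r)$. Choose $\beta\in(0,\nu/2)$ so small that
\[
\sigma:=2^\beta(1-c_3)^{1-2\beta/\nu}C_4^{2\beta/\nu}<1 .
\]
Let $r\ge r_0$, $h=\delta_0/\gamma(x_0,r)$ and $0\le t'\le\min\{t,h\}$. We claim that if $\omega(t-t',R)\le M\Phi(R)^\beta$ for all $R\ge r$, then
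\begin{equation}\label{step}
\omega(t,r)\le\begin{cases}C_4\,M\,\Phi(r)^\beta&\text{in all cases},\\ 2^{-\beta}\sigma\,M\,\Phi(r)^\beta&\text{if }t'=h.\end{cases}
\end{equation}

To see this, note that $\omega(t,r)$ is the supremum of $\int w(t)(f_1-f_2)\,d\mu$ over densities vanishing outside $B(x_0,r)$. By \eqref{dual}, this integral equals $\int w(t-t')\varphi\,d\mu$, where $\varphi$ is the reversed evolution of $f_1-f_2$ over time $t'$. Let $a:=\int\varphi_+\,d\mu=\int\varphi_-\,d\mu\le1$. We may assume $a>0$. The hypothesis implies
\[
|w(t-t')_{yz}|\le M\Phi(r)^\beta\,W(y)^\beta W(z)^\beta .
\]
By H\"older's inequality and Lemma \ref{lem_test},
\begin{align*}
\int w(t-t')\,\varphi\,d\mu&=\frac1a\iint w(t-t')_{yz}\,\varphi_+(y)\varphi_-(z)\,d\mu\,d\mu\\
&\le M\Phi(r)^\beta\,a^{1-2\beta/\nu}\,C_4^{2\beta/\nu}.
\end{align*}
When $t'=h$ we have $a\le1-c_3$. This proves \eqref{step}.

For persistence, let
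\[
M_0:=\sup_{r>0}\frac{\omega(0,r)}{\Phi(r)^\beta},\qquad M:=\sup_{t\ge0,\ r\ge r_0}\frac{\omega(t,r)}{\Phi(r)^\beta}.
\]
The number $M$ is finite, since $w$ is bounded and $\Phi$ is nondecreasing. Using \eqref{step} with $t'=\min\{t,h\}$, we get $M\le\max\{C_4M_0,\sigma M\}$. Hence $M\le C_4M_0$.

In the part $(III)$ it is clear that $M_0\le2[w_0]_{d,\beta}$. In the part $(II)$ we have $M_0\le C[w_0]_{\tau,\beta}$, because $\tau(y,z)\le1/\gamma(y,2r)\le C\Phi(r)$ for $y,z\in B(x_0,r)$.

For the smoothing estimate in the part $(II)$, fix $T<\infty$ and let
\[
M':=\sup_{t\le T,\ r\ge r_0}\frac{t^\beta\omega(t,r)}{\Phi(r)^\beta}<\infty .
\]
If $t\le2h$, the quotient is at most $4\|w_0\|_{L^\infty}$. If $t>2h$, we apply \eqref{step} with $t'=h$ and $M=(2/t)^\beta M'$, and find that the quotient is at most $\sigma M'$. Thus $M'\le4\|w_0\|_{L^\infty}$.

These bounds on the oscillation over a ball pass to the weak limit $\eps\to0$. They therefore hold for $P_tw_0$ on every ball. Finally, any two points $x\ne y$ lie in a ball $B(x_0,r)$ with $r\le2d(x,y)$, taken from a fixed countable family. For such a ball $1/\gamma(x_0,r)\le C\tau(x,y)$. This gives \eqref{intrinsic} and \eqref{metric}.
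\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem_limit}}
Let $w_\eps(t)=P^\eps_tf$. The energy identity reads
\[
\|w_\eps(t)\|_{L^2}^2+2\int_0^t\E^\eps_{t'}(w_\eps,w_\eps)\,dt'=\|f\|_{L^2}^2 .
\]
Along a subsequence, $w_\eps\rightharpoonup w$ in $L^2((0,T)\times X)$. The functions $K_\eps^{1/2}(w_\eps)_{xy}$ are bounded in $L^2((0,T)\times X\times X)$. On each bounded set where $d(x,y)$ is bounded below, $K_\eps=K$ for small $\eps$. So these functions converge weakly to $K^{1/2}w_{xy}$. In particular, $w\in L^2(0,T;\F)$.

For $\varphi\in\F$, dominated convergence gives $K_\eps^{1/2}\varphi_{xy}\to K^{1/2}\varphi_{xy}$ strongly. Hence, for every $t\le T$,
\[
\int w_\eps(t)\varphi\,d\mu\longrightarrow\int f\varphi\,d\mu-\int_0^t\E_{t'}(w,\varphi)\,dt' .
\]
Thus $w$ is the weak solution. Its uniqueness and the density of $\F$ complete the proof.\qed

\subsection{Proof of Theorem \ref{harnack}}
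If $\mu(X\setminus3B)=0$, then testing with $u$ shows that $u$ is constant. So assume $\mu(X\setminus3B)>0$, and take $\eps$ so small that $B$ is visible.

For $\varphi\in L^2$ vanishing outside $3B$, \eqref{low} gives $\E^\eps(\varphi,\varphi)\ge c_*\|\varphi\|_{L^2}^2$. The assumptions on $u$ then give $|\E^\eps(u,\varphi)|\le C_*\E^\eps(\varphi,\varphi)^{1/2}$. The positive constants $c_*,C_*$ do not depend on $\eps$.

By the Lax--Milgram theorem, there is $z_\eps\in L^2$ vanishing outside $3B$ such that $u_\eps:=u+z_\eps$ solves $\LL^\eps u_\eps=0$ in $3B$, and $\E^\eps(z_\eps,z_\eps)\le C_*^2$. As in the previous proof, any weak limit $z$ of $z_\eps$ belongs to $\F$ and satisfies $\E(z,z)=-\E(u,z)=0$. Therefore $z_\eps\rightharpoonup0$, and it suffices to prove the theorem for $u_\eps$.

Testing with the negative part of $u_\eps$ shows that $u_\eps\ge0$. The identity $u_\eps(x)\int K_\eps\,d\mu=\int u_\eps K_\eps\,d\mu$ shows that $u_\eps$ is bounded on $3B$.

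For the upper bound, apply Lemma \ref{lem_sup} to $(t/T)u_\eps$, with $f_0=T^{-1}\sup_{2B}u_\eps$. Letting $T\to\infty$ gives $u_\eps\le C\bar u_\eps$ on $B$.

For the lower bound, let $J:=(K_\eps-c_0(3r)^{-s})\1_{3B\times3B}$. By \eqref{K} and \eqref{low},
\[
0=\LL^\eps u_\eps\ge\LL^Ju_\eps-C_5\gamma u_\eps+c_5\gamma\bar u_\eps\quad\text{in }2B.
\]
Thus $v:=c_5\gamma\bar u_\eps t-e^{C_5\gamma t}u_\eps$ satisfies $\partial_tv\le\LL^Jv$ in $2B$, and $v(0)\le0$. Apply Lemma \ref{lem_bar} with $a=0$, $b=1$, $U=3B$ and $m=3^s$, on an interval $[0,c/\gamma]$ so short that $\eta\le1/2$. This gives $u_\eps\ge c\,\bar u_\eps$ on $B$.\qed

\subsection{Proof of Theorem \ref{sharp}}
Let $0<\delta\le1/8$, let $n$ be even, and put $\theta_j:=2\pi j/n$. Identify $\R^2$ with $\mathbb C$. Let $X=S_+\cup S_-$, where
\[
S_\pm:=\{\pm(1+\delta)+e^{i\theta_j}:1\le j\le n\},
\]
and give each point the mass $1/n$. The two polygons are at distance $2\delta$, attained at the points $\pm\delta$.

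On a single polygon, the Fourier modes diagonalize the operator. Since $s\ge3$, the mode with $1\le|l|\le n/2$ decays at the rate
\begin{equation}\label{gap}
\lambda_l=\frac1n\sum_{j=1}^{n-1}\frac{1-\cos l\theta_j}{|e^{i\theta_j}-1|^s}\ge c\,l^2\sum_{1\le j\le n/(2|l|)}\frac1j\ge c\log n .
\end{equation}

Let $w_0(x)=\operatorname{Re}x$, so that $[w_0]_{d,\beta}\le5$ for every $\beta\in(0,1]$. The interaction between the two polygons has norm at most $2(2\delta)^{-s}$ on $L^\infty$. By Duhamel's formula,
\[
|P_tw_0\mp(1+\delta)|\le e^{-\lambda_1t}+Ct\,\delta^{-s}\quad\text{on }S_\pm .
\]
At the times $t_n=(\log n)^{-1/2}$, the right side tends to $0$ as $n\to\infty$. Hence
\[
\liminf_{n\to\infty}\,[P_{t_n}w_0]_{d,\beta}\ge2(2\delta)^{-\beta}.
\]
Since $\delta$ is arbitrary, \eqref{metric} fails.

The upper bound in \eqref{HK} implies $p_t\le Ct\,d^{-s}$. Splitting at distance $1/2$, we would get $|P_tw_0-w_0|\le\frac12+Ct$. But $(P_{t_n}w_0-w_0)(\delta)\to1$, so this bound fails too.

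Finally, take $\delta=1/8$ and $B=B(\delta,1/2)$. Let $u_n\ge0$ be harmonic in $3B$ and equal to $\1_{S_+}$ outside $3B$. It minimizes the energy, so $\E(u_n,u_n)\le\E(\1_{S_+},\1_{S_+})\le4^s$. By \eqref{gap}, the variance of $u_n$ on each polygon tends to $0$. A fixed proportion of each polygon lies outside $3B$, so $u_n-\1_{S_+}\to0$ in $L^2$. A fixed proportion of each also lies in $B$. Therefore $\sup_Bu_n/\inf_Bu_n\to\infty$, and Theorem \ref{harnack} fails.\qed

\begin{thebibliography}{99}
\bibitem{BBCK} M. T. Barlow, R. F. Bass, Z.-Q. Chen and M. Kassmann, Non-local Dirichlet forms and symmetric jump processes, \emph{Trans. Amer. Math. Soc.} 361 (2009).
\bibitem{BDOR} L. Behn, L. Diening, J. Ok and J. Rolfes, Nonlocal equations with degenerate weights, arXiv:2409.11829.
\bibitem{BS} P. Bella and M. Sch\"affner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations, \emph{Comm. Pure Appl. Math.} 74 (2021).
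\bibitem{BGPW} A. Bendikov, A. Grigor'yan, C. Pittet and W. Woess, Isotropic Markov semigroups on ultra-metric spaces, \emph{Russian Math. Surveys} 69 (2014).
\bibitem{BKK} K. Bogdan, T. Kulczycki and M. Kwa\'snicki, Estimates and structure of $\alpha$-harmonic functions, \emph{Probab. Theory Related Fields} 140 (2008).
\bibitem{CCV} L. Caffarelli, C. H. Chan and A. Vasseur, Regularity theory for parabolic nonlinear integral operators, \emph{J. Amer. Math. Soc.} 24 (2011).
\bibitem{CC} S. Cao and Z.-Q. Chen, Heat kernel for reflected jump diffusion on Ahlfors regular domains, arXiv:2602.10448.
\bibitem{CK} Z.-Q. Chen and T. Kumagai, Heat kernel estimates for stable-like processes on $d$-sets, \emph{Stochastic Process. Appl.} 108 (2003).
\bibitem{CKW} Z.-Q. Chen, T. Kumagai and J. Wang, Stability of heat kernel estimates for symmetric non-local Dirichlet forms, \emph{Mem. Amer. Math. Soc.} 271 (2021).
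\bibitem{Choi} K. Choi, Persistence of H\"older continuity for non-local integro-differential equations, \emph{Discrete Contin. Dyn. Syst.} 33 (2013).
\bibitem{EY} L. Erd\H{o}s and H.-T. Yau, Gap universality of generalized Wigner and $\beta$-ensembles, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{FK} M. Felsinger and M. Kassmann, Local regularity for parabolic nonlocal operators, \emph{Comm. Partial Differential Equations} 38 (2013).
\bibitem{GO} G. Gilboa and S. Osher, Nonlocal operators with applications to image processing, \emph{Multiscale Model. Simul.} 7 (2008).
\bibitem{GHH} A. Grigor'yan, E. Hu and J. Hu, Two-sided estimates of heat kernels of jump type Dirichlet forms, \emph{Adv. Math.} 330 (2018).
\bibitem{Kas} M. Kassmann, A priori estimates for integro-differential operators with measurable kernels, \emph{Calc. Var. Partial Differential Equations} 34 (2009).
\bibitem{KN} A. Kiselev and F. Nazarov, A variation on a theme of Caffarelli and Vasseur, \emph{J. Math. Sci.} 166 (2010).
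\bibitem{Kom} T. Komatsu, Uniform estimates for fundamental solutions associated with non-local Dirichlet forms, \emph{Osaka J. Math.} 32 (1995).
\bibitem{LM} J.-L. Lions and E. Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications I}, Springer, 1972, Chapter 3.
\bibitem{Mur} M. Murugan, A simplified characterization of stable-like heat kernel estimates, arXiv:2602.06388.
\bibitem{Nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80 (1958).
\bibitem{ST} R. Shvydkoy and E. Tadmor, Eulerian dynamics with a commutator forcing, \emph{Trans. Math. Appl.} 1 (2017).
\end{thebibliography}
\end{document}
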